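\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Small RIP matrices give explicit Ramsey graphs\\ with cliques of size $\log^{9+o(1)}p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gamarnik showed that an $n\times p$ matrix with the Restricted Isometry Property (RIP) at sparsity $2\sqrt n+1$ defines a three-colored graph on $p$ nodes whose monochromatic cliques have size at most $2n$. This bound is polylogarithmic when $n=\log^{O(1)}p$, a regime in which no such matrix is known explicitly.

We obtain a polylogarithmic bound with two colors and with no assumption. Namely, we give a deterministic algorithm, running in time $p^{2+o(1)}$, which two-colors the edges of the complete graph on $p$ nodes so that all monochromatic cliques have size at most $(\log p)^{9+o(1)}$. The best previous bound, due to Li, is $(\log p)^C$ with an unspecified constant $C$. The construction rests on a new reduction from RIP matrices to Ramsey graphs. It applies to real and complex matrices with only polynomially many columns, and produces graphs on $\exp(n^{\Omega(1)})$ nodes.
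\end{abstract}

\section{Background}

Let $\Phi$ be an $n\times P$ matrix whose columns $u_a$ are unit vectors. Given an integer $s\le P$ and $\delta\in(0,1)$, we call $\Phi$ an $(s,\delta)$-RIP matrix if $|\|\Phi z\|^2-1|\le\delta$ for every unit vector $z$ with at most $s$ non-zero coordinates. This forces $s\le n$. The coherence of $\Phi$ is $\max_{a\ne b}|\langle u_a,u_b\rangle|$. Random matrices are RIP with $s$ of order $n/\log P$~\cite{FR}, while constructions based on coherence, such as~\cite{DeV}, stop at $s=O(\sqrt n)$. Bourgain et al.~\cite{BDFKK} passed this barrier by a small power of $n$, and K\"ummerle and Mixon~\cite{KM} recently reached $s=n^{2/3-o(1)}$. In both cases $P$ is only slightly larger than $n$.

A complete graph on $p$ nodes with two-colored edges is called $R(m;2)$ Ramsey if each of its monochromatic cliques has at most $m$ nodes. Erd\H{o}s~\cite{Erd} showed that a random coloring achieves $m=O(\log p)$, and matching this explicitly is a long-standing problem. We call a coloring \emph{explicit} if it can be computed deterministically in time $p^{O(1)}$, and \emph{strongly explicit} if the color of a given edge can be computed in time $\log^{O(1)}p$. After a long line of work, including \cite{FW,BRSW,Coh,CZ,BDT}, Li~\cite{Li23} used two-source extractors to obtain $m=(\log p)^C$ for some unspecified constant $C$. This remains the best known bound, see~\cite{Li26}.

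Gamarnik~\cite{Gam} linked the two problems. He colored each pair of columns of a real RIP matrix with $s\ge2\sqrt n+1$ according to whether its inner product lies above, below or inside the interval $[-1/(2\sqrt n),1/(2\sqrt n)]$. He proved that monochromatic cliques then have at most $2n$ nodes. An explicit matrix with $n=O(\log^2P)$ would therefore give a three-colored graph with cliques of size $O(\log^2P)$. His argument gives two colors when the entries are non-negative. It says little in the polynomial regime $P=n^{O(1)}$, and he left open both this regime and the case of complex matrices.

In this paper we use the columns of $\Phi$ as the alphabet of a code, and take the codewords as nodes. This has two consequences.

First, the reduction extends to the polynomial regime, with two colors and with real or complex entries (Theorem~\ref{thm:reduction}). Fix $\alpha>2/3$. An RIP matrix with $s=n^\alpha$ and a large enough polynomial number of columns yields an $R(s^3;2)$ Ramsey graph on $\exp(n^{\Omega(1)})$ nodes, where the coloring of~\cite{Gam} has $n^{O(1)}$ nodes. If the coherence is $n^{-1/2+o(1)}$, then any $\alpha>1/2$ suffices.

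Second, a refinement of the reduction needs only matrices small enough to be found by exhaustive search. This removes the RIP assumption and gives our main result (Theorem~\ref{thm:main}): an explicit $R(m;2)$ Ramsey graph on $p$ nodes with
\[
m=(\log p)^9(\log\log p)^{O(1)}.
\]
Equivalently, we get a constructive lower bound $\exp(k^{1/9-o(1)})$ on the $k$-th diagonal Ramsey number. We know of no earlier explicit polylogarithmic bound with a numerical exponent, and we have not tried to extract one from~\cite{Li23}. Li's graphs have two features which those of Theorem~\ref{thm:main} lack. They are Ramsey in the bipartite sense, and they are strongly explicit, whereas ours need a preprocessing step of length $p^{o(1)}$. We also do not reach the exponent $2$, which~\cite{Gam} obtains conditionally for three colors.

Several ingredients are borrowed. The plan of excluding one color by RIP and another by the low rank of a Gram matrix is Gamarnik's. The positivity of the third moment, which we add to it, is standard in the theory of spherical codes~\cite{DGS}. The code is that of Parvaresh and Vardy~\cite{PV}, analyzed as in Guruswami, Umans and Vadhan~\cite{GUV}. Thresholding a sum of $q$ terms, of which far fewer than $\sqrt q$ are faulty, parallels the use of majority in~\cite{BDT}. Our nested labels and condition (iii) below are analogues of block sources~\cite{CG} and of the non-malleability used in~\cite{CZ}. Small components found by exhaustive search appear in~\cite{BKSSW}.

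\section{Construction}

Logarithms are to base $2$. We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix.

Let $q$ be a power of two, let $N\ge2$, and let $f\in\F_q[t]$ be irreducible of degree $N$. Such an $f$ can be found deterministically in time polynomial in $N$ and $\log q$~\cite{Sho}. Our \emph{nodes} are the $q^N$ polynomials $x\in\F_q[t]$ of degree less than $N$. For integers $H\ge2$ and $d\ge1$, the \emph{label} of $x$ at $j\in\F_q$ is
\[
L^{H,d}_j(x)=\Big(j,\ x(j),\ (x^H\bmod f)(j),\ \ldots,\ (x^{H^{d-1}}\bmod f)(j)\Big)\in\F_q^{d+1}.
\]
The \emph{kernel} of a real matrix with $n$ rows and unit columns $u_a$ is the function
\[
g(a,b)=\sqrt n\,\langle u_a,u_b\rangle\quad(a\ne b),\qquad g(a,a)=0.
\]
Each of our two graphs is given by a symmetric function $F$ on pairs of nodes. The edge $(x,y)$ is colored blue if $F(x,y)>1/6$, and red otherwise.

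For the first graph, suppose $\Phi\in\R^{n\times P}$ is $(s,\delta)$-RIP with coherence at most $\mu$, where $\mu\ge n^{-1/2}$. Suppose $d$ is a positive integer such that
\[
P\ge s^{d+1}\qquad\text{and}\qquad N:=\left\lfloor 10^{-6}\,\frac{s^{1-3/d}}{dn\mu}\right\rfloor\ge2 .
\]
In particular $s\ge10^6\sqrt n$. Let $H=\lceil s^{3/d}\rceil$ and let $q$ be the largest power of two not exceeding $10^{-4}s^2/n$. Since $q\le s$, we can assign distinct columns of $\Phi$ to the elements of $\F_q^{d+1}$. Let $\G_\Phi$ be the graph given by
\[
F(x,y)=\frac1{\sqrt q}\sum_{j\in\F_q}g\big(L_j^{H,d}(x),L_j^{H,d}(y)\big).
\]

\begin{theorem}\label{thm:reduction}
The graph $\G_\Phi$ has at least $2^N$ nodes and is $R(s^3;2)$ Ramsey.
\end{theorem}

This theorem needs $s/\sqrt n$ to exceed $N$, while exhaustive search in time $2^N$ delivers a ratio of only about $\sqrt N$. The second graph makes up the difference with a tensor product of three matrices.

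Let $\kappa$ be a large absolute integer constant and let $N$ be sufficiently large. Put $\xi=\lceil\log N\rceil^\kappa$, let $q$ be the power of two with $\xi^3N^{8/3}\le q<2\xi^3N^{8/3}$, and set
\begin{equation}\label{eq:param}
m=Nq^3,\qquad d=\lceil\log m\rceil,\qquad n_1=n_3=N,\qquad n_2=\lceil\xi q/N^2\rceil .
\end{equation}
The first, second and third labels of $x$ at $j$ are
\[
x^1_j=(j,x(j)),\qquad x_j^2=L_j^{q,3}(x),\qquad x_j^3=L_j^{2,d}(x).
\]
Since $q$ is a power of two and $q^2\le2^{d-1}$, the second label is a coordinate projection of the third, and the first is a projection of the second. For $a\in\F_q^{d+1}$ we write $a^2$ and $a^1$ for these projections. We use matrices $\Phi_1,\Phi_2,\Phi_3$ with $n_1,n_2,n_3$ rows, whose columns are indexed by $\F_q^2$, $\F_q^4$, $\F_q^{d+1}$ respectively. In terms of their kernels $g_1,g_2,g_3$, define for $a,b\in\F_q^{d+1}$
\[
\gamma_3(a,b)=g_3(a,b),\quad \gamma_2(a,b)=g_2(a^2,b^2)\gamma_3(a,b),\quad \gamma_1(a,b)=g_1(a^1,b^1)\gamma_2(a,b).
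\]

\begin{proposition}\label{prop:search}
Let $s_i=\lfloor n_i/\log^6N\rfloor$. In deterministic time $2^{O(N/\log N)}$ one can find matrices $\Phi_i$ with entries $\pm n_i^{-1/2}$ such that for $i=1,2,3$:
\begin{enumerate}
\item[(i)] $\Phi_i$ is $(s_i,1/2)$-RIP;
\item[(ii)] $|g_i(a,b)|\le\log^2N$ for all $a,b$;
\item[(iii)] for any $4s_3$ distinct elements $a_k,a'_k,b_k,b'_k$ $(1\le k\le s_3)$ of $\F_q^{d+1}$,
\[
\Big|\sum_{k,l}\gamma_i(a_k,b_l)\gamma_i(a'_k,b'_l)\Big|\le N^{3/2}\log^8N .
\]
\end{enumerate}
After this search, each entry can be computed in time $N^{O(1)}$.
\end{proposition}

With these matrices, let $\G$ be the graph given by
\[
F(x,y)=\frac1{\sqrt q}\sum_{j\in\F_q}\gamma_1(x_j^3,y_j^3).
\]

\begin{theorem}\label{thm:main}
The graph $\G$ is $R(m;2)$ Ramsey. Consequently, a deterministic algorithm two-colors the complete graph on $p$ nodes so that all monochromatic cliques have size at most $(\log p)^9(\log\log p)^{O(1)}$. It spends time $p^{O(1/\log\log p)}$ on preprocessing and time $\log^{O(1)}p$ on each edge.
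\end{theorem}

We first establish three facts used in both proofs. We then prove the two theorems, and finally Proposition~\ref{prop:search}.

The first fact is a criterion for a set $S$ of nodes to span both colors. Below, $\E$ refers to independent uniform $x,y\in S$. For a function $Z$ on pairs we write $\|Z\|_{L^r}=(\E[|Z(x,y)|^r\one_{x\ne y}])^{1/r}$.

\begin{proposition}\label{prop:moment}
Let $v_x\in\R^D$, $x\in S$, satisfy $1/2\le\|v_x\|^2\le1$, and put $G(x,y)=\sqrt D\langle v_x,v_y\rangle$. If
\[
|S|\ge40D^{3/2},\qquad \E G\le1/20,\qquad \|G-F\|_{L^3}\le1/20,
\]
then $S$ spans both a red and a blue edge.
\end{proposition}

\begin{proof}
Since $G(x,x)\ge0$, we have $\E[F\one_{x\ne y}]\le\E G+\|G-F\|_{L^3}\le1/10$. If all edges were blue, the left side would exceed $\frac16\cdot\frac{39}{40}>\frac1{10}$.

Next let $M=\E v_xv_x^T$. Then $\E G^2=D\tr M^2\ge(\tr M)^2\ge1/4$, and $\E G^3=D^{3/2}\|\E v_x^{\otimes3}\|^2\ge0$. So the positive part of $G$ satisfies
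\[
\E G_+^3\ge\tfrac12\E|G|^3\ge\tfrac12(\E G^2)^{3/2}\ge\tfrac1{16}.
\]
The pairs $x=y$ contribute at most $D^{3/2}/|S|\le1/40$. As $\frac1{16}-\frac1{40}>\frac1{27}$, we get $\|G_+\|_{L^3}>1/3$. If all edges were red, this norm would be at most $1/6+1/20$.
\end{proof}

The vectors $v_x$ are allowed to depend on $S$. This lets us discard labels which occur too often, and the second fact shows that there are few of them. Given a set $C$ of nodes, call a label \emph{shared} if at least two nodes of $C$ carry it. Part (a) restates the expansion theorem of~\cite{GUV}, and part (b) is proved by the same method.

\begin{proposition}\label{prop:labels}
Let $C$ be any set of $m$ nodes.
\begin{enumerate}
\item[(a)] Suppose $m\le H^d$. For all but at most $m/4$ nodes $x\in C$, at most $8NHd$ of the labels $L_j^{H,d}(x)$ are shared.
\item[(b)] Suppose $m\ge q^3$ and $K\ge1$. Let $\pi_j(x)$ be the fraction of nodes $y\in C$ with $L_j^{q,3}(y)=L_j^{q,3}(x)$. For all but at most $q^3$ nodes $x\in C$, there are at most $20NK^{1/3}$ values of $j$ with $\pi_j(x)>1/K$.
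\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal E$ be a non-empty set of integers in $[0,H^d)$ whose base $H$ digit sums are at most $\Delta$. Let $B\ge1$ be an integer and let $T\subset\F_q^{d+1}$ satisfy $|T|<B|\mathcal E|$. We claim that at most $\max\mathcal E$ nodes have $B+\Delta N$ or more of their labels in $T$.

Write $e_0,\ldots,e_{d-1}$ for the digits of $e$. By counting coefficients, some non-zero polynomial
\[
Q(t,Y_0,\ldots,Y_{d-1})=\sum_{e\in\mathcal E}c_e(t)\,Y_0^{e_0}\cdots Y_{d-1}^{e_{d-1}},\qquad\deg c_e<B,
\]
vanishes on $T$. As $f$ has no root in $\F_q$, we may divide by a power of $f$ and assume that $f$ does not divide every $c_e$. For a node $x$, the polynomial $Q(t,x,x^H\bmod f,\ldots,x^{H^{d-1}}\bmod f)$ has degree less than $B+\Delta N$. If $x$ has that many labels in $T$, this polynomial is zero. Then $x$ is a root of the non-zero polynomial $\sum_ec_eY^e$ over the field $\F_q[t]/(f)$. The claim follows.

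For (a), take $\mathcal E=\{0,\ldots,m-1\}$, $\Delta=Hd$ and $B=q-NHd$. If $B<1$ there is nothing to prove. Let $T$ be the set of all labels of nodes of $C$. Each of these $m$ nodes has $q$ labels in $T$, so the claim forces $|T|\ge Bm$. A label carried by $k\ge2$ nodes contributes $k-1\ge k/2$ to $qm-|T|\le NHdm$. Hence a node of $C$ has on average at most $2NHd$ shared labels, and Markov's inequality gives (a).

For (b), take $H=q$ and $d=3$, and let $T$ be the set of labels carried by more than $m/K$ nodes of $C$. Let $h$ be the least positive integer with $Nh^4>|T|$. Then $h\le q$. Let $\mathcal E$ consist of the $h^3$ integers whose three digits are all less than $h$, and take $\Delta=3h$ and $B=Nh$. By the claim, all but at most $hq^2\le q^3$ nodes have fewer than $4Nh$ labels in $T$. Counting incidences between $C$ and $T$ gives
\[
|T|\,m/K\le4Nhm+hq^3\le5Nhm .
\]
If $h\ge2$, then $N(h/2)^4\le|T|\le5NhK$, so $h^3\le80K$. Thus $h\le5K^{1/3}$ in all cases.
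\end{proof}

The third fact is a vector valued form of a standard consequence of RIP, see~\cite{NT}. If $u_a$ are distinct columns of an $(s,\delta)$-RIP matrix and $z_a$ are vectors in a Euclidean space, then
\begin{equation}\label{eq:tensor}
\Big\|\sum_au_a\otimes z_a\Big\|\le\sqrt2\,\Big(\sum_a\|z_a\|^2\Big)^{1/2}+\sqrt{\frac2s}\,\sum_a\|z_a\| .
\end{equation}
For at most $s$ terms the first summand suffices, by RIP applied to each coordinate of the $z_a$. In general, sort the terms by decreasing $\|z_a\|$ and cut them into groups of $s$. In every group after the first, each $\|z_a\|$ is at most the average over the preceding group. Summing the bounds for the groups gives~\eqref{eq:tensor}.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $C$ be a set of $s^3\le H^d$ nodes. By Proposition~\ref{prop:labels}(a) there is $S\subset C$ with $|S|\ge3s^3/4$ in which every node has at most $A=8NHd$ shared labels. Since $\sqrt q\ge s/(200\sqrt n)$,
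\[
A\le A\mu\sqrt n\le16\cdot10^{-6}s/\sqrt n\le\sqrt q/40 .
\]
Let $D=qn\le10^{-4}s^2$, so that $|S|\ge40D^{3/2}$. For $x\in S$, let $v_x\in\R^D$ consist of $q$ blocks. Block $j$ is zero if the label $a=L_j^{H,d}(x)$ is shared, and is $q^{-1/2}u_a$ otherwise. Then $1/2\le\|v_x\|^2\le1$.

For $x\ne y$, the value $G(x,y)$ is obtained from the sum defining $F(x,y)$ by omitting at most $2A$ terms. Hence $|G-F|\le2A\mu\sqrt{n/q}\le1/20$. Each block of $\sum_{x\in S}v_x$ involves distinct columns, so~\eqref{eq:tensor} gives
\[
\E G=\sqrt D\,\|\E v_x\|^2\le\frac s{100}\cdot2\big(|S|^{-1/2}+s^{-1/2}\big)^2\le\frac1{20}.
\]
By Proposition~\ref{prop:moment}, $C$ is not monochromatic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We write $X\lesssim Y$ if $X\le Y\log^cN$ for all $N\ge N_0(\kappa)$, where $c$ is an absolute constant \emph{which does not depend on $\kappa$}. For example, $d\lesssim1$, $n_i\lesssim s_i$ and $|\gamma_i|\lesssim1$.

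Let $C$ be a set of $m$ nodes. We will find $S\subset C$ and vectors $v_x$ which meet the size and norm conditions of Proposition~\ref{prop:moment} and satisfy
\begin{equation}\label{eq:goal}
\E G\lesssim\xi^{-1/2},\qquad\|G-F\|_{L^3}^3\lesssim\xi^{-1/2}.
\end{equation}
For $\kappa$ large enough, this shows that $C$ is not monochromatic.

\medskip\noindent\emph{Step 1: the vectors.}
Apply Proposition~\ref{prop:labels}(a) to the third labels, and Proposition~\ref{prop:labels}(b) with $K=1,2,4,\ldots,2^{d+1}$. At most $m/4+(d+2)q^3\le m/2$ nodes are exceptional. Let $S$ consist of the others. Each $x\in S$ has $\lesssim N$ shared third labels, and for every real $K\ge1$ satisfies
\begin{equation}\label{eq:heavy}
\#\{j:\pi_j(x)>1/K\}\lesssim NK^{1/3},\qquad\sum_{j:\ \pi_j(x)\le1/K}\pi_j(x)\lesssim NK^{-2/3}.
\end{equation}
The first bound follows by rounding $K$ up to a power of two, since $\pi_j(x)>2^{-d-1}$ always. The second follows from the first by summing over dyadic ranges of $\pi_j(x)$.

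Put $K_0=\xi^3N^{3/2}$ and define
\[
U_j=\{x\in S:\ x_j^3\text{ is not shared}\},\qquad A_j=\{x\in U_j:\ \pi_j(x)\le1/K_0\}.
\]
By~\eqref{eq:heavy}, every $x\in S$ satisfies
\begin{equation}\label{eq:active}
\#\{j:x\notin A_j\}\lesssim\xi N^{3/2},\qquad\sum_{j:\ x\in A_j}\pi_j(x)\lesssim\xi^{-2}.
\end{equation}
Let $w_j(x)=u_{x_j^1}\otimes u_{x_j^2}\otimes u_{x_j^3}$, where the factors are columns of $\Phi_1,\Phi_2,\Phi_3$ respectively. Set
\[
v_x=q^{-1/2}\big(\one_{x\in A_j}w_j(x)\big)_{j\in\F_q}\in\R^D,\qquad D=qn_1n_2n_3\le2\xi q^2 .
\]
For large $N$ we have $1/2\le\|v_x\|^2\le1$ by~\eqref{eq:active}, and $|S|\ge Nq^3/2\ge40D^{3/2}$.

\medskip\noindent\emph{Step 2: the mean of $G$.}
Fix $j$. In this step $a$ ranges over the $q$ possible first labels at $j$, and $b$ over the $q^3$ possible second labels at $j$. We write $b\to a$ if $b$ projects to $a$. Let $m\nu_a$ and $m\nu_b$ be the numbers of nodes of $A_j$ carrying these labels, and put
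\[
\rho_b=\nu_b+q^{-3},\qquad\rho_a=\sum_{b\to a}\rho_b=\nu_a+q^{-1},\qquad\sigma_a=\Big(\sum_{b\to a}\rho_b^2\Big)^{1/2}.
\]
Note that $\sum_a\rho_a=\sum_b\rho_b\le2$. The vector $\bar w_j=m^{-1}\sum_{x\in A_j}w_j(x)$ can be built in three stages:
\[
z_b=\frac1m\sum_{x\in A_j:\ x_j^2=b}u_{x_j^3},\qquad z_a=\sum_{b\to a}u_b\otimes z_b,\qquad\bar w_j=\sum_au_a\otimes z_a .
\]
The third labels of the nodes of $A_j$ are distinct, so~\eqref{eq:tensor} applies at every stage. Using $m=Nq^3$, the first two stages give
\[
\|z_b\|\lesssim\sqrt{\frac{\nu_b}m}+\frac{\nu_b}{\sqrt N}\lesssim\frac{\rho_b}{\sqrt N},\qquad\|z_a\|\lesssim\frac1{\sqrt N}\Big(\sigma_a+\frac{\rho_a}{\sqrt{n_2}}\Big),
\]
and the third gives
\begin{equation}\label{eq:four}
N\|\bar w_j\|^2\lesssim\sum_b\rho_b^2+\frac1{n_2}\sum_a\rho_a^2+\frac1N\Big(\sum_a\sigma_a\Big)^2+\frac1{Nn_2}.
\end{equation}
We sum each of the four terms over $j$.

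Since $\sum_b\nu_b^2\le m^{-1}\sum_{x\in A_j}\pi_j(x)$, the first term sums to $\lesssim1$ by~\eqref{eq:active}.

Two distinct nodes have equal first labels for fewer than $N$ values of $j$. So $\sum_j\sum_a\nu_a^2\le N+q/m$, and the second term sums to $\lesssim N/n_2\le N^{1/3}$.

For the third term, call $b$ large if more than $m/q$ nodes of $C$ carry it, and small otherwise. There are fewer than $q$ large labels at $j$. By the triangle and Cauchy--Schwarz inequalities,
\[
\sum_a\sigma_a\le\sum_{b\text{ large}}\rho_b+\Big(q\sum_{b\text{ small}}\rho_b^2\Big)^{1/2}.
\]
The first sum on the right is at most $2$. Therefore
\begin{align*}
\Big(\sum_a\sigma_a\Big)^2&\lesssim\sum_{b\text{ large}}\nu_b+q\sum_{b\text{ small}}\nu_b^2+q^{-2}\\
&\le\frac1m\sum_{x\in S}\Big(\one_{\pi_j(x)>1/q}+q\,\pi_j(x)\one_{\pi_j(x)\le1/q}\Big)+q^{-2}.
\end{align*}
By~\eqref{eq:heavy} with $K=q$, the third term sums to $\lesssim q^{1/3}\le2\xi N^{8/9}$.

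The fourth term sums to $q/(Nn_2)\le N/\xi$, and this bound dominates the other three. Hence $\sum_j\|\bar w_j\|^2\lesssim1/\xi$, and
\[
\E G=\sqrt D\,\|\E v_x\|^2\le\sqrt{2\xi}\,q\cdot\frac4q\sum_j\|\bar w_j\|^2\lesssim\xi^{-1/2}.
\]
This is the first half of~\eqref{eq:goal}.

\medskip\noindent\emph{Step 3: cancellation between different $j$.}
Fix $i\in\{1,2,3\}$ and write $\Gamma_j(x,y)=\gamma_i(x_j^3,y_j^3)$. This vanishes when $x=y$. We claim that for $j\ne j'$ and $X,Y\subset U_j\cap U_{j'}$,
\begin{equation}\label{eq:rect}
\Big|\sum_{x\in X,\,y\in Y}\Gamma_j(x,y)\Gamma_{j'}(x,y)\Big|\lesssim N^{-1/2}|X||Y|+N(|X|+|Y|).
\end{equation}
If $X$ or $Y$ has fewer than $s_3$ elements, this follows from $|\gamma_i|\lesssim1$. Suppose both have at least $s_3$ elements and they are disjoint. The third labels of their nodes at $j$ and $j'$ are then all distinct, because they are not shared and each label records its position. So we may average (iii) over all $s_3$-element subsets of $X$ and of $Y$, which gives~\eqref{eq:rect}. Finally, for general $X,Y$, let $J$ be a uniformly random subset of $S$. The sum in~\eqref{eq:rect} is four times the expected sum over $(X\cap J)\times(Y\setminus J)$, so the disjoint case suffices.

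Now consider sets $R_j\subset U_j\times U_j$ with the following two properties.
\begin{itemize}
\item Each $R_j\cap R_{j'}$ is a disjoint union of rectangles $X\times Y$, for which the quantities $|X|+|Y|$ add up to at most $8m$.
\item The count $\chi(x,y)=\#\{j:(x,y)\in R_j\}$ is at most $B$ whenever $x\ne y$, where $B\ge N$.
\end{itemize}
Let $Z=\sum_j\one_{R_j}\Gamma_j$. Expanding the square and applying~\eqref{eq:rect} to the terms with $j\ne j'$, we get
\[
\sum_{x,y\in S}Z^2\lesssim\sum_{x\ne y}\chi+N^{-1/2}\sum_{x,y\in S}\chi^2+q^2Nm .
\]
The pairs $x=y$ contribute at most $q^2m$ to $\sum\chi^2$. Dividing by $|S|^2\ge m^2/4$ and using $q^2N\le m$ gives $\|Z\|_{L^2}^2\lesssim N^{-1/2}B\|\chi\|_{L^1}+1$. Since $|Z|\lesssim B$, we conclude that
\begin{equation}\label{eq:cube}
\|Z\|_{L^3}^3\lesssim N^{-1/2}B^2\|\chi\|_{L^1}+B .
\end{equation}

\medskip\noindent\emph{Step 4: the distance from $G$ to $F$.}
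Distinct $x,y\in A_j$ have distinct third labels at $j$. Distinguishing cases according to the first of the three labels in which they differ, we find
\[
\sqrt{n_1n_2n_3}\,\langle w_j(x),w_j(y)\rangle=\gamma_1+\sqrt{n_1}\,\one_{x_j^1=y_j^1}\,\gamma_2+\sqrt{n_1n_2}\,\one_{x_j^2=y_j^2}\,\gamma_3,
\]
where each $\gamma_i$ is evaluated at $(x_j^3,y_j^3)$. Hence, for distinct $x,y\in S$,
\[
\sqrt q\,(G-F)=-Z_0-Z_1+\sqrt{n_1}\,Z_2+\sqrt{n_1n_2}\,Z_3 .
\]
Here $Z_0$ is the sum of $\gamma_1(x_j^3,y_j^3)$ over those $j$ with $(x,y)\notin U_j\times U_j$, so $|Z_0|\lesssim N$. For $i=1,2,3$, the function $Z_i$ is the sum $Z$ of Step~3, formed with $\gamma_i$ and the following sets $R_j$.

For $Z_1$ we take $R_j=(U_j\times U_j)\setminus(A_j\times A_j)$. This is a disjoint union of two rectangles, so $R_j\cap R_{j'}$ is a disjoint union of four. By~\eqref{eq:active}, $\chi\lesssim\xi N^{3/2}$. Thus~\eqref{eq:cube} gives $\|Z_1\|_{L^3}^3\lesssim\xi^3N^4$.

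For $Z_2$ we take $R_j=\{(x,y)\in A_j\times A_j:\ x_j^1=y_j^1\}$. Then $R_j\cap R_{j'}$ is a union of squares $X\times X$ over disjoint sets $X$, and we may take $B=N$. Thus $\|Z_2\|_{L^3}^3\lesssim N^{5/2}$.

For $Z_3$ we take $R_j=\{(x,y)\in A_j\times A_j:\ x_j^2=y_j^2\}$. The intersections have the same form as for $Z_2$, and again $B=N$. Now~\eqref{eq:active} gives $\|\chi\|_{L^1}\lesssim\xi^{-2}$. Thus $\|Z_3\|_{L^3}^3\lesssim\xi^{-2}N^{3/2}$.

Since $n_1n_2\le2\xi q/N$ and $q^{3/2}\ge\xi^{9/2}N^4$, we obtain
\[
\|G-F\|_{L^3}^3\lesssim q^{-3/2}\Big(N^3+\xi^3N^4+N^4+(\xi q/N)^{3/2}\xi^{-2}N^{3/2}\Big)\lesssim\xi^{-1/2}.
\]
This proves~\eqref{eq:goal}, so $\G$ is $R(m;2)$ Ramsey.

Given a large $p$, take $N=\lceil\log p\rceil$ and keep the first $p$ of the $q^N$ nodes. By~\eqref{eq:param}, $m\le8\xi^9N^9=(\log p)^9(\log\log p)^{O(1)}$. The preprocessing consists of finding $f$ and running the search of Proposition~\ref{prop:search}. After that, $\sqrt{qn_1n_2n_3}\,F(x,y)$ is an integer computable in time $N^{O(1)}$, and it determines the color of $(x,y)$.
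\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:search}]
We find $\Phi_1,\Phi_2,\Phi_3$ in this order, and impose all three cases of (iii) when choosing $\Phi_3$. Let $\Phi$ be the current matrix, with $n$ rows, $P$ columns and target sparsity $s$. Then $\sqrt N\le n\le N$ and $P=2^{O(\log^2N)}$. Put $r=2\lceil n/\log^3N\rceil$ and $r'=2\lceil\log^3N\rceil$.

Suppose first that the signs of the entries are independent and uniform. Let $U$ be a submatrix with $s$ columns. By \cite[Theorem 4.6.1]{Ver}, there is an absolute constant $c$ such that for all $\theta\ge0$,
\[
\Pr\big(\|U^TU-I\|>c\max(\epsilon,\epsilon^2)\big)\le2e^{-\theta^2},\qquad\epsilon=(\sqrt s+\theta)/\sqrt n .
\]
As $s\le r=o(n)$, integration gives $(\E\|U^TU-I\|^r)^{1/r}=O(\sqrt{r/n})=o(1)$. For large $N$ we therefore have $\E\|U\|^r\le2^r$ and
\begin{equation}\label{eq:t1}
\E\tr\big[(2(U^TU-I))^r\big]\le2^{-r}.
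\end{equation}
By Khintchine's inequality, for even $k$ a linear form in independent signs with coefficient vector $\beta$ has $k$-th moment at most $(\sqrt k\,\|\beta\|)^k$. For the kernel $g$ of $\Phi$ this gives
\begin{equation}\label{eq:t2}
\E\big(g(a,b)/\log^2N\big)^{r'}\le2^{-r'}.
\end{equation}

Now let $\Phi=\Phi_3$. A sum in (iii) equals $W\log^8N$, where
\[
W=\sum_{k,l}M_{kl}\,g_3(a_k,b_l),\qquad M_{kl}=\psi_{kl}\,g_3(a'_k,b'_l),
\]
and the numbers $\psi_{kl}\in[-1,1]$ are determined by $\Phi_1$ and $\Phi_2$. Let $U,U',V'$ be the submatrices whose columns are indexed by the $a_k$, the $a'_k$ and the $b'_l$. They are independent. Conditionally on them, $W$ is a linear form in the signs of the columns $b_l$. The norm of its coefficient vector is the Frobenius norm
\[
\|UM\|_F\le\|U\|\sqrt n\,\|(U')^TV'\|_F\le\sqrt{ns}\,\|U\|\,\|U'\|\,\|V'\| .
\]
Hence $\E W^r\le(8\sqrt{rns})^r$. Since $n=N$, for large $N$ this gives
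\begin{equation}\label{eq:t3}
\E\big(W/N^{3/2}\big)^r\le2^{-r}.
\end{equation}

There are at most $4P^{4s}=2^{o(r)}$ random variables of the types in~\eqref{eq:t1} and~\eqref{eq:t3}, and at most $P^2=2^{o(r')}$ of the type in~\eqref{eq:t2}. All of them are non-negative, and their sum has expectation less than $1$. Whenever this sum is less than $1$, the required properties hold.

The sum is a polynomial of degree at most $4r$ in the signs. So its expectation is unchanged if the signs are only $4r$-wise independent. Such signs are obtained by taking one bit of each value of a random polynomial of degree less than $4r$ over $\F_{2^\ell}$, where $nP\le2^\ell<2nP$. There are at most $(2nP)^{4r}=2^{O(N/\log N)}$ such polynomials. We try them all, testing the required properties by enumeration in time $P^{O(s)}=2^{O(N/\log N)}$ each. A successful polynomial determines any entry in time $N^{O(1)}$.
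\end{proof}

We now spell out what Theorem~\ref{thm:reduction} gives in the polynomial regime. Let $s=\lfloor n^\alpha\rfloor$, fix a small $\epsilon>0$, and fix an integer $d>3/\epsilon$. If $\alpha>1/2$, the coherence is $n^{-1/2+o(1)}$ and $P\ge s^{d+1}$, then for large $n$ the number of nodes $p$ satisfies $\log p\ge n^{\alpha-1/2-\epsilon}$.

For $\alpha>2/3$ and $P\ge s^{d+2}$, no assumption on the coherence is needed. By RIP, the squared inner products of one column with any $s-1$ others add up to at most $\delta^2<1$. So a greedy choice retains at least $P/s$ columns with coherence at most $(s-1)^{-1/2}$, and we get $\log p\ge n^{3\alpha/2-1-\epsilon}$.

In both cases the cliques have size at most $n^{3\alpha}=\log^{O(1)}p$, and the exponent tends to $6$ as $\alpha\to1$ and $\epsilon\to0$. A matrix computable in time $n^{O(1)}$ gives a strongly explicit graph. Complex matrices are covered by replacing each column $u$ with $(\operatorname{Re}u,\operatorname{Im}u)$. This doubles $n$, preserves RIP and does not increase the coherence.

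The third moment also removes the third color under the original hypothesis of~\cite{Gam}. Keep the color of the pairs with inner product above $1/(2\sqrt n)$ and merge the other two. For unit vectors in $\R^n$, the computation in Proposition~\ref{prop:moment} gives $\E G_+^3\ge1/2$. On a clique $S$ of the merged color we have $\E G_+^3\le1/8+n^{3/2}/|S|$. So $|S|\le\frac83n^{3/2}$, which is $O(\log^3P)$ when $n=O(\log^2P)$.

Two questions remain. The first is whether the search in Proposition~\ref{prop:search} can be replaced by an algebraic construction, which would make $\G$ strongly explicit. The second is the question of~\cite{Gam} about explicit RIP matrices with $s\ge\sqrt n$ and $n=\log^{O(1)}P$. Our argument does not provide them, because the vectors $v_x$ depend on the clique being excluded.

\begin{thebibliography}{BDFKK11}

\bibitem[BKSSW10]{BKSSW} B.~Barak, G.~Kindler, R.~Shaltiel, B.~Sudakov and A.~Wigderson, \emph{Simulating independence: new constructions of condensers, Ramsey graphs, dispersers, and extractors}, J. ACM \textbf{57} (2010).

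\bibitem[BRSW12]{BRSW} B.~Barak, A.~Rao, R.~Shaltiel and A.~Wigderson, \emph{2-source dispersers for $n^{o(1)}$ entropy, and Ramsey graphs beating the Frankl--Wilson construction}, Ann. of Math. \textbf{176} (2012).

\bibitem[BDT17]{BDT} A.~Ben-Aroya, D.~Doron and A.~Ta-Shma, \emph{An efficient reduction from two-source to non-malleable extractors: achieving near-logarithmic min-entropy}, STOC 2017.

\bibitem[BDFKK11]{BDFKK} J.~Bourgain, S.~Dilworth, K.~Ford, S.~Konyagin and D.~Kutzarova, \emph{Explicit constructions of RIP matrices and related problems}, Duke Math. J. \textbf{159} (2011).

\bibitem[CZ19]{CZ} E.~Chattopadhyay and D.~Zuckerman, \emph{Explicit two-source extractors and resilient functions}, Ann. of Math. \textbf{189} (2019).

\bibitem[CG88]{CG} B.~Chor and O.~Goldreich, \emph{Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. \textbf{17} (1988).

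\bibitem[Coh16]{Coh} G.~Cohen, \emph{Two-source dispersers for polylogarithmic entropy and improved Ramsey graphs}, STOC 2016.

\bibitem[DGS77]{DGS} P.~Delsarte, J.-M.~Goethals and J.~J.~Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977).

\bibitem[DeV07]{DeV} R.~DeVore, \emph{Deterministic constructions of compressed sensing matrices}, J. Complexity \textbf{23} (2007).

\bibitem[Erd47]{Erd} P.~Erd\H{o}s, \emph{Some remarks on the theory of graphs}, Bull. Amer. Math. Soc. \textbf{53} (1947).

\bibitem[FR13]{FR} S.~Foucart and H.~Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}, Birkh\"auser, 2013.

\bibitem[FW81]{FW} P.~Frankl and R.~M.~Wilson, \emph{Intersection theorems with geometric consequences}, Combinatorica \textbf{1} (1981).

\bibitem[Gam20]{Gam} D.~Gamarnik, \emph{Explicit construction of RIP matrices is Ramsey-hard}, Comm. Pure Appl. Math. \textbf{73} (2020); arXiv:1805.11238.

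\bibitem[GUV09]{GUV} V.~Guruswami, C.~Umans and S.~Vadhan, \emph{Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes}, J. ACM \textbf{56} (2009).

\bibitem[KM26]{KM} C.~K\"ummerle and D.~G.~Mixon, \emph{Explicit restricted isometries with $k=m^{2/3-o(1)}$}, arXiv:2611.14475.

\bibitem[Li23]{Li23} X.~Li, \emph{Two source extractors for asymptotically optimal entropy, and (many) more}, FOCS 2023.

\bibitem[Li26]{Li26} X.~Li, \emph{Asymptotically optimal two source extractors for arbitrary constant entropy rate}, arXiv:2611.32086.

\bibitem[NT09]{NT} D.~Needell and J.~A.~Tropp, \emph{CoSaMP: iterative signal recovery from incomplete and inaccurate samples}, Appl. Comput. Harmon. Anal. \textbf{26} (2009).

\bibitem[PV05]{PV} F.~Parvaresh and A.~Vardy, \emph{Correcting errors beyond the Guruswami--Sudan radius in polynomial time}, FOCS 2005.

\bibitem[Sho90]{Sho} V.~Shoup, \emph{New algorithms for finding irreducible polynomials over finite fields}, Math. Comp. \textbf{54} (1990).

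\bibitem[Ver18]{Ver} R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
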